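\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Measurable rigidity of the Teichm\"uller horocycle flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Ratner's rigidity theorem for moduli spaces of flat surfaces.
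Every measurable isomorphism between the horocycle flows of two $\SL$-orbit closures is,
up to a horocycle map and a real rel translation, $\SL$-equivariant and linear in period coordinates.
We deduce a measurable form of Royden's Theorem: outside low complexity, the Teichm\"uller horocycle flow
determines the topological type of the surface, and it commutes with no measure-preserving transformations
other than its own time maps. The same holds for the earthquake flow. Distinct components of strata of
Abelian differentials have non-isomorphic horocycle flows.
\end{abstract}

\maketitle

\noindent AMS Mathematics Subject Classification: 32G15; 30F60; 37A17; 37A35.

\noindent Keywords: Horocycle flow; earthquake flow; measurable rigidity; Teichm\"uller space.

\section{Introduction}

This paper concerns the horocycle flow on moduli space, regarded only as a measure-preserving flow.
We show that it remembers the linear structure of the space on which it acts, and through this the Teichm\"uller metric.

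\subsection{Background}
Let $\Q_{g,n}$ be the space of unit area holomorphic quadratic differentials on Riemann surfaces
of genus $g$ with $n$ unlabelled punctures, up to isomorphism. The group $G=\SL$ acts on it and preserves
the Masur--Veech probability measure. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
u^-_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad P=\{u_tg_s:s,t\in\R\}.
\]
The first two families give the Teichm\"uller geodesic flow and the horocycle flow.
Each horocycle projects into a horosphere of Teichm\"uller space, that is, a level set of extremal length \cite{Mas}.

Royden \cite{Roy} and Earle--Kra \cite{EK} proved that, outside low complexity, the isometries of
Teichm\"uller space are extended mapping classes. Ivanov \cite{Iv} recovered this from the geometry at infinity.
Su and Tan \cite{ST} showed that the metric can be forgotten: a $C^1$-diffeomorphism sending horospheres
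to horospheres is already an extended mapping class.

For hyperbolic surfaces, horocycles are rigid in a much stronger sense. Ratner \cite{Rat} proved that
a \emph{measurable} isomorphism between the horocycle flows of two finite area surfaces comes from an isometry,
up to a time shift. Witte \cite{Wit} extended this to unipotent flows on homogeneous spaces.
Geodesic flows behave in the opposite way: those of closed hyperbolic surfaces are all isomorphic \cite{OW}.

It is natural to ask whether Ratner's theorem holds on moduli space. The theorems of Eskin, Mirzakhani and
Mohammadi \cite{EM,EMM} do not apply directly, since they assume invariance under $P$.
For the horocycle flow alone there are classification results in special loci \cite{BSW}, but Chaika, Smillie and
Weiss \cite{CSW} showed that the analogue of Ratner's orbit closure theorem is false; see the survey \cite{CW}.
The closest earlier work on conjugacies concerns Thurston's earthquake flow. Mirzakhani \cite{Mir} proved that
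it is measurably isomorphic to the horocycle flow, and Arana-Herrera and Wright \cite{AW} studied its
\emph{continuous} symmetries. We know of no earlier proof that the horocycle flows in different genera
are non-isomorphic.

\subsection{Main theorems}
\begin{definition}
An \emph{isomorphism of horocycle flows} is an invertible measure-preserving map $\varphi$, defined almost everywhere,
such that $\varphi\circ u_t=u_t\circ\varphi$ almost everywhere for each $t$.
\end{definition}

Our first result is a measurable form of Royden's Theorem.

\begin{theorem}\label{thm:royden}
Suppose that $2g+n\ge5$ and $2g'+n'\ge5$. Let $\varphi:\Q_{g,n}\to\Q_{g',n'}$ be an isomorphism of horocycle flows.
Then $(g,n)=(g',n')$, and there is $\tau\in\R$ such that $\varphi=u_\tau$ almost everywhere.
\end{theorem}

\begin{remark}
The hyperelliptic involution identifies $\Q_{2,0}$ with $\Q_{0,6}$, so closed surfaces of genus two are also covered.
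The theorem also describes the isomorphisms that conjugate $u_t$ to $u_{ct}$ for some $c\ne0$.
They are the elements of $P$ and their compositions with complex conjugation, which is the map induced by
the orientation-reversing mapping classes.
\end{remark}

Combining Theorem \ref{thm:royden} with Mirzakhani's isomorphism gives the following.

\begin{corollary}
The earthquake flows of closed surfaces of distinct genera $g,g'\ge2$, with their Lebesgue class invariant
probability measures, are not isomorphic. Every invertible measure-preserving transformation that commutes with
the earthquake flow is one of its time maps. Up to a time shift, Mirzakhani's map is the only measurable
isomorphism between the earthquake flow and the horocycle flow.
\end{corollary}

Theorem \ref{thm:royden} is deduced from a statement about arbitrary \emph{invariant submanifolds}, that is,
$\GL$-orbit closures in strata of Abelian or quadratic differentials. In this generality there may be
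\emph{real rel translations} $\Rel_w$. These move the zeros horizontally while fixing the absolute periods, and they
commute with the horocycle flow (see \S\ref{sec:leaves}). A map is \emph{locally linear} if it is given in period
coordinates by real matrices.

\begin{theorem}\label{thm:main}
Let $\varphi$ be an isomorphism between the horocycle flows on the unit area loci of two invariant submanifolds
$\M_1$ and $\M_2$, each with its natural probability measure. Then
\[
\varphi=u_\tau\circ\Rel_w\circ\,\Psi\qquad\text{almost everywhere},
\]
where $\tau\in\R$, $\Rel_w$ is a real rel translation of $\M_2$, and $\Psi:O_1\to O_2$ is a locally linear,
area-preserving, $\GL$-equivariant diffeomorphism. Here $O_i$ is the complement in $\M_i$ of finitely many
proper invariant submanifolds.
\end{theorem}

In particular, the dimension of an invariant submanifold is an isomorphism invariant of its horocycle flow.
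For Teichm\"uller curves we recover Ratner's theorem. For strata we can identify $\Psi$.

\begin{theorem}\label{thm:abelian}
In Theorem \ref{thm:main}, suppose that $\M_1$ and $\M_2$ are connected components of strata of Abelian differentials
of genus at least two, without marked points. Then $\M_1=\M_2$, and $\Psi$ is the action of $I$ or $-I\in G$.
\end{theorem}

The proof begins as Ratner's does, by comparing $\varphi$ with $g_{-s}\varphi g_s$ for small $s$.
Her argument rests on the polynomial divergence of nearby horocycles. On moduli space the divergence is distorted by the
Kontsevich--Zorich cocycle and is not polynomial. Our substitute is Proposition \ref{prop:key}: if two horocycles are
close for half of the time up to $e^{2L}$, then their base points are close after flowing by $g_{-L}$.
It is similar in spirit to the isolation estimates of \cite{EMM}, and it needs only Forni's spectral gap.
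It shows that a symmetry close to the identity is a translation by a horocycle-invariant family of cohomology classes.
We classify these families in Proposition \ref{prop:sections}. After a correction, $\varphi$ then commutes with $P$.

A second use of Proposition \ref{prop:key} shows that the corrected map preserves stable and unstable leaves.
It therefore preserves three linear foliations, and this forces it to satisfy Cauchy's functional equation.
(The measure rigidity results of the preprint \cite{BEFR} may give another route to this step. We do not use them.)
Finally we use the theorem of the fixed part, in the manner of Filip \cite{Fil2}, to pass from linear maps to Riemann surfaces.

\subsection{Organization of the article}
Notation and quoted results are collected in \S\ref{sec:prelim}. The two propositions on horocycles are proved in
\S\ref{sec:horo} and applied to isomorphisms in \S\ref{sec:iso}. Theorem \ref{thm:main} is proved in
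\S\ref{sec:linear}, and Theorems \ref{thm:royden} and \ref{thm:abelian} in \S\ref{sec:royden}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Invariant submanifolds}
Periods and cohomology of a quadratic differential always refer to its orientation double cover.
By \cite{EM,EMM}, an invariant submanifold is an immersed suborbifold, defined in period coordinates by real linear equations.
Its unit area locus carries an ergodic $G$-invariant probability measure $\mu$, whose cone is Lebesgue measure in these coordinates.
By Moore's theorem, $u_t$ and $g_t$ are ergodic for each $t\ne0$.

We discard the self-crossings and the points whose automorphism group is larger than the generic one.
They form a closed invariant null set. We write $\M$ for the connected manifold that remains, and $M$ for its unit area locus.

The real and imaginary parts of the periods give charts $x=(a,b)\in\R^d\times\R^d$ on $\M$. Each transition map applies
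one real matrix to both $a$ and $b$. Thus the tangent bundle of $\M$ is $V\oplus V$ for a flat real vector bundle $V$,
and $a,b$ are sections of $V$. For a tangent vector $v$ at $x$, we denote by $x+v$ the endpoint of the straight segment
that starts at $x$ with velocity $v$, if this segment exists in $\M$. A matrix $h\in\GL$ acts by
\[
h(a,b)=(h_{11}a+h_{12}b,\ h_{21}a+h_{22}b).
\]
Parallel transport gives linear maps $V_x\to V_{hx}$, which form the Kontsevich--Zorich cocycle.
We use them to identify the fibres along an orbit, and omit them from the notation.

Let $p$ be the projection from $V$ to absolute cohomology. The flat bundle $R=\ker p$ has finite monodromy.
The intersection form gives a parallel skew form $\langle\cdot,\cdot\rangle$ on $V$ that vanishes on $R$,
and the area of $x$ is $\langle a,b\rangle$. Put
\[
H_x=\{w\in V_x:\langle w,a\rangle=\langle w,b\rangle=0\},\qquad \bar H=H/R .
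\]
Then $V=\R a\oplus\R b\oplus H$, and $H$ is $G$-invariant. We give $V$ the continuous norm of \cite{AGY},
\[
\|w\|_x=\sup_\sigma\frac{|w(\sigma)|}{|x(\sigma)|},
\]
where $\sigma$ runs over the saddle connections of $x$ and $x(\sigma)$ is the period of $\sigma$.
For $h\in G$ with operator norm $|h|$, we have $|h|^{-1}\|w\|_x\le\|w\|_{hx}\le|h|\,\|w\|_x$.

We use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item The Lyapunov exponents of $g_t$ on $H$ lie in the open interval $(-1,1)$.
\item The bundle $\bar H$ has no nonzero measurable $G$-invariant subbundle on which all Lyapunov exponents vanish.
\item A closed $P$-invariant subset of the unit area locus of a stratum is a finite union of unit area loci of
invariant submanifolds. Invariant submanifolds are algebraic subvarieties.
\end{enumerate}
\end{theorem}

Part (1) is Forni's spectral gap \cite{For} on $\bar H$; the exponents on $R$ are zero. For (2), such a subbundle
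would lie in the Forni subspace \cite[Appendix A]{EM}, which meets $p(V)$ trivially \cite{AEM}.
Part (3) is proved in \cite{EMM} and \cite{Fil1}.

\subsection{An equivariant exponential map}
The tangent space of $M$ at $x$ is
\[
T_x=\mathfrak{sl}(2,\R)\oplus H_x\oplus H_x ,
\]
where $v=(X,w_1,w_2)$ stands for the vector $Xx+(w_1,w_2)$. The derivative $Dh$ of $h\in G$ conjugates $X$
and acts on the pair $(w_1,w_2)$ as a matrix. Put
\[
\|v\|=\max\{|X_{11}|,|X_{12}|,|X_{21}|,\|w_1\|_x,\|w_2\|_x\}.
\]
Then $\|Dh\|\le C|h|^2$ for a constant $C$.

Let $\exp_x v$ be the unit area multiple of $x+v$, when the latter exists. The map $\exp_x$ is a diffeomorphism near $0$, and
\[
h(\exp_xv)=\exp_{hx}(Dh\,v).
\]
If $y=\exp_xv$, we call $v$ a \emph{displacement} of $y$ from $x$. Let $B(x,\delta)$ be the set of points having a displacement
from $x$ of norm less than $\delta$.

Define $r(x)$ as the minimum of three numbers: $1$, the length of the shortest saddle connection of $x$, and the supremum of
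the radii of the balls about $0$ on which $\exp_x$ is defined and injective. This is a Borel function, bounded away from zero on
compact sets. Equivariance gives $r(hx)\ge r(x)/(C|h|^2)$. The essential infimum of $r$ is zero, because $\mu$ has full support
and $M$ contains surfaces with arbitrarily short saddle connections.

For $v\in T_x$ put $\rho(v)=\|v\|/r(x)$. A point has at most one displacement from $x$ with $\rho<1$. Fix $N\ge2$ such that
\begin{equation}\label{eq:N}
\rho(Dg_s\,v)\le N\rho(v)\quad\text{and}\quad\rho(Du_s\,v)\le N\rho(v)\qquad\text{for }|s|\le1 .
\end{equation}

\begin{definition}
A point $y$ is \emph{near} $x$ if it has a displacement $v$ from $x$ with $\rho(v)<1/N$.
\end{definition}

\subsection{Stable and unstable leaves}\label{sec:leaves}
There is a $g_t$-invariant splitting $T=T^u\oplus T^0\oplus T^s$. The three summands have coordinates
$(X_{12},w_1)$, $X_{11}$ and $(X_{21},w_2)$ respectively. Let $\pi^u$ be the projection to $T^u$.
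The flow is isometric on $T^0$. By Theorem \ref{thm:known}(1), there is $\chi>0$ such that all exponents on $T^u$ are
greater than $\chi$ and all exponents on $T^s$ are less than $-\chi$.

Call $x$ \emph{regular} if it satisfies the conclusion of Oseledets' theorem on $T^u$ and $T^s$ in both time directions, and if
\[
\lim\frac{\log r(g_tx)}{t}=0,\qquad \liminf r(g_tx)=0,
\]
both as $t\to+\infty$ and as $t\to-\infty$. Almost every point is regular. Indeed, $\log r\circ g_1-\log r$ is bounded,
so the first limit exists by Birkhoff's theorem, and it is zero by recurrence. The second condition follows from ergodicity.

\begin{lemma}\label{lem:leaves}
Let $x$ be regular.
\begin{enumerate}
\item The map $\exp_x$ is defined and injective on $T^u_x$ and on $T^s_x$. We denote the images by $W^u(x)$ and $W^s(x)$.
\item If $g_ty$ is near $g_tx$ for all sufficiently negative $t$, then $y\in W^u(x)$.
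If this holds for all sufficiently large $t$, then $y\in W^s(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the unstable case; the other is symmetric. For $v\in T^u_x$ we have $\rho(Dg_tv)\to0$ as $t\to-\infty$.
So (1) follows from equivariance.

For (2), let $v_t$ be the displacement of $g_ty$ from $g_tx$ with $\rho(v_t)<1/N$. By \eqref{eq:N} and uniqueness,
$v_{t+s}=Dg_sv_t$ for $|s|\le1$. Hence $y=\exp_xv$ for a vector $v$ with $\|Dg_tv\|<r(g_tx)\le1$ for all sufficiently negative $t$.
The $T^s$-component of $v$ is zero, since otherwise it would grow exponentially. The $T^0$-component has constant norm,
and it is zero because $\liminf r(g_tx)=0$.
\end{proof}

In period charts, $T^u$ consists of the vectors $(\alpha,0)$ with $\langle\alpha,b\rangle=0$. Consider any straight segment in $\M$
along which $b$ is constant. If we divide the coordinate $a$ of each of its points by the area of that point,
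we obtain a straight segment in $M$ tangent to $T^u$. So the leaves of the foliation $\{b=\mathrm{const}\}$ of $\M$ are
the unstable leaves saturated by the matrices $\diag(\lambda,1)$, $\lambda>0$. In the same way, the leaves of
$\{a=\mathrm{const}\}$ are the stable leaves saturated by the matrices $\diag(1,\lambda)$.

For a parallel section $w$ of $R$, the \emph{real rel translation} is $\Rel_w(x)=x+(w,0)$. It is defined at every regular point.
It is a translation in charts, preserves area, and has inverse $\Rel_{-w}$, so it preserves $\mu$.
It commutes with $u_t$. Moreover $\Rel_w\Rel_{w'}=\Rel_{w+w'}$ and $g_{-s}\Rel_wg_s=\Rel_{e^{-s}w}$ almost everywhere.

\section{The geometry of horocycles}\label{sec:horo}

\subsection{Divergence of nearby horocycles}
For bounded time, the divergence of horocycles is polynomial.

\begin{lemma}\label{lem:poly}
There is a constant $C$ such that, for every nonzero $v\in T_x$ and every $\eta>0$, the set of $\tau\in[-1,1]$ with
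$\|\pi^uDu_\tau v\|\le\eta$ has measure at most $C(\eta/\|v\|)^{1/2}$.
\end{lemma}

\begin{proof}
For $v=(X,w_1,w_2)$, the coordinates of $\pi^uDu_\tau v$ are
\[
X_{12}-2\tau X_{11}-\tau^2X_{21}\qquad\text{and}\qquad w_1+\tau w_2 .
\]
The norms at $x$ and $u_\tau x$ are uniformly comparable. Take either the first coordinate, or a suitable linear functional
of norm one applied to the second. We obtain a real polynomial of degree at most two, with a coefficient of size at least $\|v\|$,
whose absolute value is $O(\eta)$ on the set in question. The claim is the usual sublevel set estimate for such polynomials.
\end{proof}

The next proposition controls arbitrarily long times. It makes no genericity assumption on $y$.

\begin{proposition}\label{prop:key}
There are a Borel set $K\subset M$ with $\mu(K)>0.99$ and a number $\delta>0$ with the following property.
Let $x,y\in M$ and $L\ge0$. Suppose that the set
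\[
J=\{t\in[0,e^{2L}]:\ u_tx\in K,\ u_ty\in B(u_tx,\delta)\}
\]
has measure at least $\frac12e^{2L}$. Then $g_{-L}y$ is near $g_{-L}x$.
\end{proposition}

\begin{proof}
Let $K$ be the set of points $z$ such that, for all $l\ge0$,
\begin{equation}\label{eq:K}
\|Dg_{-l}|_{T^u_z}\|\le C_1e^{-\chi l},\qquad r(g_{-l}z)\ge C_1^{-1}e^{-\chi l/2}.
\end{equation}
We fix $C_1$ so large that $\mu(K)>0.99$. Let $\delta<N^{-3}C_1^{-1}$. For $t\in J$, let $v_t$ be the displacement of $u_ty$
from $u_tx$ with $\|v_t\|<\delta$. Then $\rho(v_t)<N^{-3}$.

Suppose that $g_{-L}y$ is not near $g_{-L}x$. We have $g_{-L}u_t=u_{te^{-2L}}g_{-L}$ and $0\le te^{-2L}\le1$.
So \eqref{eq:N} gives $\rho(Dg_{-L}v_t)\ge N^{-2}$ for every $t\in J$. Hence there is a smallest integer $n(t)\in[1,L]$ with
$\rho(Dg_{-n(t)}v_t)\ge N^{-3}$. By minimality and \eqref{eq:N},
\begin{equation}\label{eq:exit}
N^{-3}\le\rho(Dg_{-n(t)}v_t)<N^{-2}.
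\end{equation}

Fix $n$, and let $J_n=\{t\in J:n(t)=n\}$. Change the time variable to $\tau=te^{-2n}$, so that $g_{-n}u_t=u_\tau g_{-n}$.
The range of $\tau$ has length $e^{2L-2n}\ge1$, so it is covered by at most $2e^{2L-2n}$ intervals of length one.
Let $I$ be one of these intervals, and suppose that $\tau_0,\tau\in I$ correspond to $t_0,t\in J_n$. Put
\[
v=Dg_{-n}v_{t_0},\qquad v'=Dg_{-n}v_t .
\]
Both $v'$ and $Du_{\tau-\tau_0}v$ are displacements of $u_\tau g_{-n}y$ from $u_\tau g_{-n}x$.
Both have $\rho<1$, by \eqref{eq:exit} and \eqref{eq:N}. They are therefore equal.
Since $\pi^u$ commutes with $Dg_{-n}$, we obtain from \eqref{eq:K} and \eqref{eq:exit} that
\[
\|\pi^uDu_{\tau-\tau_0}v\|=\|Dg_{-n}\pi^uv_t\|\le C_1\delta e^{-\chi n},\qquad
\|v\|\ge N^{-3}C_1^{-1}e^{-\chi n/2}.
\]
Keep $\tau_0$ fixed and let $\tau$ vary. By Lemma \ref{lem:poly}, the set of $\tau\in I$ that correspond to points of $J_n$
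has measure at most $C_2\delta^{1/2}e^{-\chi n/4}$, where $C_2$ depends only on $M$ and $C_1$.

Summing over the intervals $I$ and returning to the variable $t$, we get
$|J_n|\le2C_2\delta^{1/2}e^{-\chi n/4}e^{2L}$. Thus
\[
|J|\le 2C_2\,\delta^{1/2}e^{2L}\sum_{n\ge1}e^{-\chi n/4}.
\]
If $\delta$ is small enough, independently of $x$, $y$ and $L$, this is less than $\frac12e^{2L}$. This is a contradiction.
\end{proof}

\subsection{Cohomology classes invariant along horocycles}
A measurable section $w$ over $M$ is \emph{horocycle-invariant} if $w(u_tx)=w(x)$ almost everywhere for each $t$.
The section $b$ of $V$ is an example.

\begin{proposition}\label{prop:sections}
Every horocycle-invariant measurable section of $H$ agrees almost everywhere with a parallel section of $R$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the space of horocycle-invariant sections of $\bar H\otimes\C$, modulo null sets.
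We first show that $\mathcal W=0$. Suppose not.

\medskip
\textbf{Step 1:} There is an eigensection for the geodesic flow.

Given finitely many elements of $\mathcal W$, the space of linear relations among their values at $x$ is a $u_t$-invariant
function of $x$. By ergodicity it is constant. Hence $\dim\mathcal W$ is at most the rank of $\bar H$.
Since $g_s$ normalizes the horocycle flow, it acts on $\mathcal W$. This action is continuous for convergence in measure.
So there are $\kappa\in\C$ and $w\in\mathcal W$, nonzero almost everywhere, such that for all $s$ and $t$,
\begin{equation}\label{eq:eigen}
w(u_tg_sx)=e^{-\kappa s}w(x)\qquad\text{for almost every }x.
\end{equation}
The norm of $w(x)$ at $g_sx$ is $e^{s\operatorname{Re}\kappa}\|w(g_sx)\|$. By recurrence, $\operatorname{Re}\kappa$ is a
Lyapunov exponent of $\bar H$. Therefore $|\operatorname{Re}\kappa|<1$.

\medskip
\textbf{Step 2:} We have $\kappa=0$.

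Take $m$ greater than the rank of $\bar H$, and distinct numbers $\sigma_1,\dots,\sigma_m\in(0,1)$.
For almost every $x$ there is a nontrivial relation
\[
\sum_jc_j\,w(u^-_{\sigma_j}x)=0 .
\]
Let $\tau\in(0,1)$ be rational and put $\lambda_j=1-\sigma_j\tau$. Matrix multiplication gives
\[
u^-_{\sigma_j/\lambda_j}\,u_\tau=\begin{pmatrix}\lambda_j&\tau\\0&\lambda_j^{-1}\end{pmatrix}u^-_{\sigma_j}.
\]
Let $y_j=u^-_{\sigma_j/\lambda_j}u_\tau x$. By \eqref{eq:eigen}, $w(u^-_{\sigma_j}x)=\lambda_j^\kappa w(y_j)$.
Applying \eqref{eq:eigen} once more, we find that for almost every $x$ and all integers $s$,
\begin{equation}\label{eq:relation}
\sum_jc_j\lambda_j^\kappa\,w(g_sy_j)=0 .
\end{equation}

Choose a compact set of measure greater than $1-1/m$ on which $w$ is continuous and nonzero.
For almost every $x$, Birkhoff's theorem provides arbitrarily large integers $s$ for which all the points $g_sy_j$ lie in this set.
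These points differ by elements $u^-_\sigma$ with $\sigma=O(e^{-2s})$. Along a subsequence they converge to a single point $z$,
and $w(z)\ne0$. Passing to the limit in \eqref{eq:relation} gives
\[
\sum_jc_j(1-\sigma_j\tau)^\kappa=0 .
\]
This holds for every rational $\tau\in(0,1)$. So all Taylor coefficients in $\tau$ vanish:
\[
\binom{\kappa}{k}\sum_jc_j\sigma_j^k=0\qquad(k\ge0).
\]
By Vandermonde's determinant, the sums cannot all vanish. Hence $\kappa$ is a nonnegative integer, and Step 1 gives $\kappa=0$.

\medskip
\textbf{Step 3:} The case $\kappa=0$ is impossible.

Taking the real or imaginary part, we may assume that $w$ is real. It is $P$-invariant.
Let $E_x$ be the smallest subspace of $\bar H_x$ that contains $w(hx)$ for Haar-almost every $h\in G$.
This defines a nonzero measurable $G$-invariant subbundle.

Almost every element of $G$ lies in $\pm Pu^-_\sigma$ for some $\sigma$. So, for almost every $x$, the space $E_x$ is spanned by
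finitely many vectors $w(y)$ with $y=\pm u^-_\sigma x$, and we may choose the points $y$ from any given conull set.
For $s\ge0$, the norm of $w(y)$ at $g_sx$ is comparable to its norm at $g_sy$, which is $\|w(g_sy)\|$.
By recurrence, $w(y)$ has forward exponent zero. Thus no exponent of $E$ is positive.
The rotation by $\pi/2$ preserves $\mu$ and $E$ and conjugates $g_s$ to $g_{-s}$, so no exponent is negative either.
This contradicts Theorem \ref{thm:known}(2).

\medskip
We have shown that a horocycle-invariant section of $H$ takes its values in $R$. Pass to a connected finite cover of $M$ on which
the flat bundle $R$ is trivial. The geodesic flow on this cover is ergodic by Hopf's argument, and so the horocycle flow is
ergodic by Moore's theorem. The coefficients of the section in a parallel frame are therefore constant.
\end{proof}

\section{Horocycle-preserving isomorphisms}\label{sec:iso}

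\subsection{Symmetries close to the identity}

\begin{proposition}\label{prop:local}
Let $\delta$ be as in Proposition \ref{prop:key}. Let $\theta$ be an isomorphism of the horocycle flow on $M$ with itself.
If $\theta x\in B(x,\delta)$ on a set of measure greater than $0.9$, then $\theta=u_\tau\Rel_w$ for some $\tau$ and $w$.
\end{proposition}

\begin{proof}
The set of $x\in K$ with $\theta x\in B(x,\delta)$ has measure greater than $1/2$. Apply Birkhoff's theorem to the horocycle flow.
For almost every $x$, the pair $(x,\theta x)$ satisfies the hypothesis of Proposition \ref{prop:key} for all large $L$.
By Lemma \ref{lem:leaves}, $\theta x=\exp_xv(x)$ for a unique $v(x)\in T^u_x$. This vector depends measurably on $x$.

In period charts, write $v(x)=(\tau(x)b+w(x),0)$ with $w(x)\in H_x$. The bundle $T^u$ is invariant under $Du_t$, so uniqueness gives
$v(u_tx)=Du_tv(x)$ almost everywhere. This says that $\tau$ and $w$ are horocycle-invariant.
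Hence $\tau$ is constant, and $w$ is a parallel section of $R$ by Proposition \ref{prop:sections}.
\end{proof}

\subsection{The geodesic flow is preserved}
From now on, $\varphi:M_1\to M_2$ is an isomorphism of horocycle flows, and $\mu_i$ is the measure on $M_i$.

\begin{proposition}\label{prop:P}
We can write $\varphi=u_\tau\Rel_w\psi$, where $\psi:M_1\to M_2$ is an isomorphism that commutes with $P$.
\end{proposition}

\begin{proof}
Consider the vector space of pairs $z=(\tau,w)$, where $\tau\in\R$ and $w$ is a parallel section of $R$ over $\M_2$.
Put $\Phi_z=u_\tau\Rel_w$. The map $z\mapsto\Phi_z$ is a homomorphism, and it is injective by Lemma \ref{lem:leaves}(1). Also
\[
g_{-s}\Phi_zg_s=\Phi_{D_sz},\qquad\text{where }D_s(\tau,w)=(e^{-2s}\tau,e^{-s}w).
\]

Each $\varphi_s=g_{-s}\varphi g_s$ is an isomorphism of horocycle flows, and $\varphi_s\varphi^{-1}$ tends to the identity in measure
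as $s\to0$. By Proposition \ref{prop:local}, $\varphi_s=\Phi_{z(s)}\varphi$ for all small $s$.
Since $\varphi_{s+s'}=g_{-s}\varphi_{s'}g_s$, such a formula holds for all $s$, and
\[
z(s+s')=D_sz(s')+z(s).
\]
The left side is symmetric in $s$ and $s'$, so $(D_1-1)z(s)=(D_s-1)z(1)$. Thus $z(s)=(D_s-1)z_0$, where $z_0=(D_1-1)^{-1}z(1)$.
The map $\psi=\Phi_{-z_0}\varphi$ satisfies
\[
g_{-s}\psi g_s=\Phi_{z(s)-D_sz_0}\,\varphi=\psi . \qedhere
\]
\end{proof}

After changing $\psi$ on a null set, we may assume that it is Borel and commutes with every element of $P$ at every point of
a $P$-invariant conull set \cite[Proposition B.5]{Zim}.

\subsection{Stable and unstable leaves are preserved}
A measurable conjugacy of geodesic flows need not respect these leaves. The next proof uses the horocycle flow again.

\begin{proposition}\label{prop:leaves}
There is a $g_t$-invariant conull set $M'\subset M_1$ such that, for $x,x'\in M'$,
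\[
x'\in W^s(x)\ \Longrightarrow\ \psi x'\in W^s(\psi x),\qquad
x'\in W^u(x)\ \Longrightarrow\ \psi x'\in W^u(\psi x).
\]
\end{proposition}

\begin{proof}
Take $K\subset M_2$ and $\delta$ from Proposition \ref{prop:key}. Choose a compact set $A\subset\psi^{-1}(K)$ with $\mu_1(A)>0.98$
on which $\psi$ is continuous. By compactness there is $\delta'>0$ such that
\[
z,z'\in A,\quad z'\in B(z,\delta')\quad\Longrightarrow\quad\psi z'\in B(\psi z,\delta).
\]
Let $\Omega$ be the set of points $z$ such that, for every $S>0$, we have $u_tz\in A$ for at least three quarters of the times
$t\in[0,S]$. The maximal ergodic inequality gives $\mu_1(\Omega)>0.9$. Let $M'$ consist of the points $x$ at which $\psi$ is
$P$-equivariant, such that $x$ and $\psi x$ are regular, and such that $g_sx$ visits $\Omega$ with frequency $\mu_1(\Omega)$
in both time directions.

Let $x,x'\in M'$ with $x'=\exp_xv$. If $v\in T^s_x$, we consider times $s\to+\infty$. If $v\in T^u_x$, we consider times $s\to-\infty$.
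In both cases $\|Dg_sv\|\le e^{-\chi|s|}$ for large $|s|$, where $\chi$ is the constant for $M_1$. Put $c=\chi/6$.
Since $\|Du_t\|\le C(1+|t|)^2$, we have
\[
u_tg_sx'\in B(u_tg_sx,\delta')\qquad\text{for }0\le t\le e^{2c|s|},
\]
once $|s|$ is large.

Call $s$ \emph{good} if $g_sx$ and $g_sx'$ both lie in $\Omega$. Let $s$ be good with $|s|$ large, and let $0\le L\le c|s|$.
For at least half of the times $t\in[0,e^{2L}]$, both $u_tg_sx$ and $u_tg_sx'$ lie in $A$. So Proposition \ref{prop:key} applies to
the pair $(g_s\psi x,g_s\psi x')$. We conclude that
\begin{equation}\label{eq:window}
g_t\psi x'\ \text{ is near }\ g_t\psi x\qquad\text{for all }t\in[s-c|s|,\,s].
\end{equation}

Each of the two orbits visits $\Omega$ with frequency greater than $1/2$. Hence, for every large $S$, there is a good time $s$
of the relevant sign with $S\le|s|\le(1+c)S$. It follows that the intervals in \eqref{eq:window} cover all sufficiently large times
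of that sign. Lemma \ref{lem:leaves}(2) completes the proof.
\end{proof}

\section{Linearity in period coordinates}\label{sec:linear}

Extend $\psi$ to an area-preserving map $\Psi:\M_1\to\M_2$ by $\Psi(\lambda x)=\lambda\psi(x)$ for $\lambda>0$.
It commutes with the upper triangular matrices with positive diagonal. By Proposition \ref{prop:leaves} and \S\ref{sec:leaves},
its restriction to a conull set sends leaves into leaves for each of the three foliations
\begin{equation}\label{eq:web}
\{a=\mathrm{const}\},\qquad\{b=\mathrm{const}\},\qquad\{a+b=\mathrm{const}\}.
\end{equation}
For the third foliation, note that it is the image of the first under $u_{-1}$.

\subsection{A functional equation}
The following lemma is proved by the familiar majority argument; compare \cite{BLR}.

\begin{lemma}\label{lem:cauchy}
Let $F_1,F_2,F_3:\R^d\to\R^{d'}$ be measurable. Suppose that $F_1(a)+F_2(b)=F_3(a+b)$ for all $(a,b)$ in a set $E$ of positive measure.
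Then there are a linear map $\Lambda$ and constants $c_1,c_2$ such that $F_1(a)=\Lambda a+c_1$ and $F_2(b)=\Lambda b+c_2$
for all $(a,b)$ in a subset of $E$ of positive measure.
\end{lemma}

\begin{proof}
Let $I=[-1,1]^d$. After translating and rescaling at a density point, we may assume that $E$ contains all of $2I\times2I$ except
for a set of measure $\eta$, where $\eta$ is as small as we wish.

Fix $h\in I$. For all $(a,b)\in I\times I$ outside a set of measure $2\eta$, both $(a+h,b)$ and $(a,b+h)$ lie in $E$, and then
\[
F_1(a+h)-F_1(a)=F_2(b+h)-F_2(b).
\]
By Fubini's theorem there is a vector $\Lambda(h)$ such that each side equals $\Lambda(h)$ outside a subset of $I$ of measure $O(\eta)$.
This vector is unique and depends measurably on $h$.

For $h,h'\in\frac12I$ we can choose $a\in\frac12I$ such that $a$ is not exceptional for $h$ or $h+h'$, and $a+h$ is not exceptional for $h'$.
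This gives $\Lambda(h+h')=\Lambda(h)+\Lambda(h')$. A measurable solution of this equation is the restriction to $\frac12I$ of a linear map,
which we also call $\Lambda$. By Fubini's theorem, there is $a\in\frac14I$ such that $F_1(a+h)=F_1(a)+\Lambda h$ for all
$h\in\frac12I$ outside a set of measure $O(\eta)$. So $F_1-\Lambda$ is constant on $\frac14I$ outside a set of measure $O(\eta)$.
The same holds for $F_2-\Lambda$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:piece}
On some set of positive measure, $\Psi$ agrees with a locally linear map.
\end{lemma}

\begin{proof}
Choose period charts in $\M_1$ and $\M_2$ whose images are convex cones, and a set $E$ of positive measure in the first chart
whose image lies in the second. We take $E$ inside the conull set on which the foliations \eqref{eq:web} are preserved.
Write $\Psi=(\Psi_1,\Psi_2)$ in these charts.

A leaf meets a chart in countably many plaques. So, for fixed $b$, the function $a\mapsto\Psi_2(a,b)$ takes only countably many values on $E$.
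It follows that the set of triples $(a,a_0,b)$ with $(a,b),(a_0,b)\in E$ and $\Psi_2(a,b)=\Psi_2(a_0,b)$ has positive measure.
Fixing a suitable $a_0$, we find a subset of $E$ of positive measure on which $\Psi_2$ is a measurable function of $b$ alone.

Repeat this argument for the other two foliations. We obtain a set of positive measure on which
\[
\Psi(a,b)=(F_1(a),F_2(b)),\qquad F_1(a)+F_2(b)=F_3(a+b).
\]
By Lemma \ref{lem:cauchy}, $\Psi(a,b)=(\Lambda a+c_1,\Lambda b+c_2)$ on a smaller set of positive measure.
This set contains two points of one ray, and $\Psi$ is homogeneous. Hence $c_1=c_2=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{Step 1:} The map $\Psi$ has a derivative almost everywhere.

By homogeneity, we may take the set in Lemma \ref{lem:piece} to be a cone. Its translates by the maps $g_n$, $n\in\Z$,
cover almost all of $\M_1$. So, up to a null set, $M_1$ is a countable disjoint union of sets $E_k$, on each of which $\Psi$ agrees with
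a locally linear map $\Psi^k$ defined on a neighbourhood of $E_k$.

For $x$ in the cone over $E_k$, let $\Lambda_x:V_x\to V_{\Psi x}$ be the linear map that represents $\Psi^k$ at $x$.
Two locally linear maps that agree on a measurable set agree in a neighbourhood of almost every point of that set.
Hence $\Lambda_x$ is independent of our choices almost everywhere. In particular, it is equivariant almost everywhere under each
positive diagonal matrix.

\medskip
\textbf{Step 2:} The map $\Psi$ is linear along almost every leaf.

We claim that for almost every $x\in M_1$ and Lebesgue-almost every $v\in T^u_x$,
\begin{equation}\label{eq:leaflinear}
\Psi(x+v)=\Psi x+\Lambda_xv,\qquad\Lambda_{x+v}=\Lambda_x .
\end{equation}
Here $\Lambda_x$ acts on both coordinates of $v$, and the second equation refers to parallel transport along the two straight segments.

Let $\nu$ be a probability measure on the bundle $T^u$ in the class of $\mu_1$ times Lebesgue measure.
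The distributions of $x$ and $x+v$ under $\nu$ are absolutely continuous with respect to $\mu_1$. Fix $\varepsilon>0$.
There is $\eta>0$ such that both distributions give mass less than $\varepsilon$ to every set of $\mu_1$-measure less than $\eta$.
Choose finitely many compact sets $A_k\subset E_k$ whose union has measure greater than $1-\eta$.

For every $n$, both $g_{-n}x$ and $g_{-n}(x+v)$ lie in $\bigcup A_k$ with $\nu$-probability at least $1-2\varepsilon$.
Also $\|Dg_{-n}v\|\to0$ almost surely. So, for large $n$ and with probability at least $1-3\varepsilon$, these two points lie in the
same $A_k$, and the segment between them lies in the domain of $\Psi^k$. Then \eqref{eq:leaflinear} holds for the pair
$(g_{-n}x,Dg_{-n}v)$. By equivariance it holds for $(x,v)$. Since $\varepsilon$ is arbitrary, the claim follows.

The same argument applies to $T^s$. By equivariance under positive diagonal matrices, \eqref{eq:leaflinear} holds for almost every
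$x\in\M_1$ and almost every vector $v=(\alpha,0)$ or $v=(0,\beta)$ for which $x+v$ is defined.

\medskip
\textbf{Step 3:} The map $\Psi$ is linear on open sets.

Apply Step 2 first to $(x,(\alpha,0))$ and then to $(x+(\alpha,0),(0,\beta))$. By Fubini's theorem, for almost every $x$ we obtain
\[
\Psi\bigl(x+(\alpha,\beta)\bigr)=\Psi x+(\Lambda_x\alpha,\Lambda_x\beta)
\]
for almost all sufficiently small $(\alpha,\beta)$.

Let $O_1$ be the set of points of $\M_1$ having a neighbourhood on which $\Psi$ agrees almost everywhere with a locally linear map
into $\M_2$. We have just shown that this open set is conull. We redefine $\Psi$ on a null set so that it is locally linear on $O_1$.
The set $O_1$ is invariant under $P$ and under scaling. By Theorem \ref{thm:known}(3), its complement in the original orbit closure is
a finite union of proper invariant submanifolds. In particular, $O_1$ is $\GL$-invariant.
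A locally linear map intertwines the vector fields that generate the $\GL$-action. Hence $\Psi$ is $\GL$-equivariant on $O_1$.

Applying the same reasoning to $\psi^{-1}$, we obtain a set $O_2\subset\M_2$ on which $\Psi^{-1}$ is locally linear.
Since $\Psi$ is an isomorphism of measure classes, its derivative on $O_1$ is invertible, and the local inverses of $\Psi$ agree
almost everywhere with $\Psi^{-1}$. Hence $\Psi(O_1)\subset O_2$, and likewise $\Psi^{-1}(O_2)\subset O_1$.
The two maps are continuous and inverse to each other almost everywhere, so they are inverse diffeomorphisms.
Together with Proposition \ref{prop:P}, this proves Theorem \ref{thm:main}. \qed

\section{A measurable form of Royden's Theorem}\label{sec:royden}

In this section $\Psi:O_1\to O_2$ is the map of Theorem \ref{thm:main}. We are in one of two cases.

In the setting of Theorem \ref{thm:abelian}, the fibre of $V/R$ at $(X,\omega)$ is $H^1(X,\R)$.

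In the setting of Theorem \ref{thm:royden}, we take $\M_i$ to be the principal stratum, which has full measure.
It consists of the differentials $q$ with simple zeros and with a simple pole at every puncture.
Let $\hat X$ be the double cover on which $\sqrt q$ is defined. All singularities are fixed by the covering involution, so $R=0$,
and the fibre of $V$ is the anti-invariant cohomology $H^1_-(\hat X,\R)$.

In both cases $V/R$ is a polarized integral variation of Hodge structure of weight one.
The set $O_1$ is a smooth quasi-projective variety, by Theorem \ref{thm:known}(3), and $\Psi$ is holomorphic.

\subsection{The Hodge structure is preserved}
Since $\Psi$ preserves area, its derivative preserves the form $\langle\cdot,\cdot\rangle$, whose kernel is $R$.
So it induces a parallel symplectic isomorphism $L$ from the bundle $V/R$ over $O_1$ to the pullback by $\Psi$ of the bundle $V/R$ over $O_2$.

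\begin{lemma}\label{lem:hodge}
The map $L$ sends $H^{1,0}$ onto $H^{1,0}$.
\end{lemma}

\begin{proof}
The theorem of the fixed part \cite[Theorem 7.22]{Sch} states that the Hodge components of a parallel section of a polarized
integral variation of Hodge structure over a smooth quasi-projective variety are parallel.
So the component $L'$ of $L$ that maps $H^{1,0}$ to $H^{0,1}$, and vanishes on $H^{0,1}$, is parallel.

At a point $x=(a,b)$, the class $p(a+ib)$ is of type $(1,0)$. Its image under $L$ is the corresponding class at $\Psi x$,
which is also of type $(1,0)$. Thus $L'p(a+ib)=0$. In a period chart, $L'$ is constant, while $p(a+ib)$ ranges over an open
subset of $(V/R)\otimes\C$. Hence $L'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:royden}}
Let $Q(X)$ be the space of integrable holomorphic quadratic differentials on $X$, with the $L^1$-norm.
We use the following form of Royden's theorem, due to Earle and Markovic \cite{EaM}.
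If $X$ and $X'$ are surfaces of finite type that both satisfy $2g+n\ge5$, then every complex linear isometry of $Q(X)$ onto $Q(X')$
is a unimodular constant times the map induced by a conformal isomorphism.

Let $\pi$ denote the projection to the moduli space of Riemann surfaces. A variation $q+\varepsilon q'$ within $Q(X)$ changes
$\sqrt q$ to first order by $\varepsilon q'/(2\sqrt q)$. This is an anti-invariant holomorphic form on $\hat X$.
By counting dimensions, the tangent space to the fibre of $\pi$ is exactly $H^{1,0}_-(\hat X)$.
By Lemma \ref{lem:hodge}, $\pi\circ\Psi$ is locally constant on the fibres of $\pi$.

Almost every $X$ has no automorphisms and is such that $O_1\cap Q(X)$ is the complement of a proper algebraic subset of $Q(X)$.
This complement is connected, so $\Psi$ maps it into a single fibre $Q(X')$. For almost every $X$, the surface $X'$ also has no
automorphisms. We obtain a holomorphic map
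\[
\Psi:O_1\cap Q(X)\to Q(X').
\]
It preserves the norm, so it is locally bounded and extends holomorphically to $Q(X)$.
It commutes with multiplication by $\C^*$, so the extension is linear. The two spaces have the same dimension.
Thus $\Psi$ restricts to a linear isometry of $Q(X)$ onto $Q(X')$.

It follows that $X'$ is isomorphic to $X$, that $(g,n)=(g',n')$, and that $\Psi(q)=cq$ on $Q(X)$ for some $c$ with $|c|=1$.
By continuity, $\pi\circ\Psi=\pi$ on $O_1$. Since $\Psi$ commutes with $g_t$, the differentials $q$ and $cq$ determine the same
parametrized geodesic in moduli space. As $X$ has no automorphisms, $c=1$.
So $\Psi$ is the identity. Since $R=0$, we conclude that $\varphi=u_\tau$. \qed

\subsection{Proof of Theorem \ref{thm:abelian}}
We first show that the monodromy of $\M_2$ generates the full endomorphism ring of $H_1(X',\Z)$, where $X'$ is an underlying surface.

Every component of a stratum contains a surface that consists of a single horizontal cylinder \cite{KZ}.
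Let $c_0$ be its core curve. Each horizontal saddle connection appears once on the bottom and once on the top of the cylinder.
Joining the two copies of its midpoint gives a closed regular geodesic $c_j$ that meets $c_0$ once.
The curves $c_0,c_1,\dots,c_k$ generate $H_1(X',\Z)$. Each is the core of a cylinder, and shearing that cylinder by a full twist
gives a loop in the stratum. So the ring generated by the monodromy contains the maps
\[
N_j=\langle\cdot,c_j\rangle c_j\qquad(0\le j\le k).
\]
Up to sign, the elements $N_0$, $N_0N_j$, $N_iN_0$ and $N_iN_0N_j$ include all the maps $\langle\cdot,c_j\rangle c_i$.
These span the endomorphism ring, because the intersection form is unimodular.
The same conclusion holds over $O_2$, whose complement has real codimension at least two. By duality it also holds on cohomology.

Now let $\Psi(X,\omega)=(X',\omega')$. Since $L$ is parallel and $\Psi$ is a diffeomorphism, the lattice $L(H^1(X,\Z))$ in $H^1(X',\R)$
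is invariant under monodromy. It is therefore invariant under all endomorphisms of $H^1(X',\Z)$, and so it is a real multiple of $H^1(X',\Z)$.
Since $L$ is symplectic, the two lattices are equal.

By Lemma \ref{lem:hodge}, $L$ is an isomorphism of polarized integral Hodge structures. Torelli's theorem gives a biholomorphism
$f:X'\to X$ with $L=\pm f^*$. Hence $\omega'=\pm f^*\omega$, that is, $\Psi x=\pm x$ for every $x\in O_1$.
It follows that $\M_1=\M_2$. The set where $\Psi x=x$ is $\GL$-invariant, so by ergodicity it is null or conull.
Thus $\Psi$ is the action of $-I$ or of $I$. \qed

\end{document}
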